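\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ff}{\mathfrak f}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Incidences for smooth families of curves]{A Szemer\'edi--Trotter type theorem for smooth families of curves in every dimension}
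\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version for finite sets of the Tao--Wright theorem on averages along curves. Take any $d$-parameter family of curves in a $d$-dimensional space, real $C^\infty$ or holomorphic, that satisfies H\"ormander's condition. Locally, away from a closed nowhere dense set, we bound the number of incidences between $m$ points and $n$ curves. Up to a factor $(mn)^\eps$, the exponents are those of the $L^p$-improving inequalities for the family. The curves need not be algebraic, the points need not be separated, and no subgraph is forbidden. As special cases, $n$ points and $n$ curves have $O(n^{7/6+\eps})$ such incidences when $d=3$ and $O(n^{10/9+\eps})$ when $d=4$. For translates of any compact arc with nonvanishing torsion the bound is $O(n^{1+2/(d(d+1))+\eps})$. These exponents cannot be lowered in general.
\end{abstract}
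\maketitle

\section{Introduction}
Szemer\'edi and Trotter \cite{ST} showed that $m$ points and $n$ lines in $\RR^2$ have $O(m^{2/3}n^{2/3}+m+n)$ incidences. T\'oth \cite{Toth} carried this to $\CC^2$, and Zahl \cite{Zahl} proved a theorem for algebraic surfaces in $\RR^4$ that includes complex lines and complex unit circles. Zahl's argument rests on polynomial partitioning and the crossing lemma, and he observed that the second tool has no known substitute in higher dimensions.

In higher dimensions the exponents should also change, since they should reflect how the family is curved. When finite sets are replaced by sets of positive measure, Tao and Wright \cite{TW} found the right exponents for every smooth $d$-parameter family of curves in $d$ dimensions. We show that the same exponents govern finite sets.

Let $\FF$ be $\RR$ or $\CC$. The word \emph{smooth} means $C^\infty$ in the first case and holomorphic in the second, and dimensions are taken over $\FF$.

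\begin{defn}
A \emph{family of curves in dimension $d\ge2$} is a $(d+1)$-dimensional manifold $Z$ with smooth submersions $\pi_1\colon Z\to M_1$ and $\pi_2\colon Z\to M_2$ to $d$-dimensional manifolds. For $i=1,2$, let $X_i$ be a nowhere zero smooth vector field tangent to the fibers of $\pi_i$.
\end{defn}

The elements of $M_2$ are the points, those of $M_1$ are the curves, and those of $Z$ are the incidences. Thus $X_1$ slides a point along its curve, and $X_2$ turns a curve about its point. For a word $w$ in the letters $1,2$, define $X_w$ by $X_{iw}=[X_i,X_w]$. The degree $\deg w\in\mathbb N^2$ records the number of ones and of twos. H\"ormander's condition says that the $X_w$ span each tangent space. Let $W$ be the set of words of length at most $d$.

\begin{defn}
A point $z\in Z$ is \emph{regular} if the fields $X_w$, $w\in W$, span $T_zZ$ and every subfamily of them has constant rank near $z$. Consider the sums $\deg w_0+\dots+\deg w_d$ for which $w_j\in W$ and $X_{w_0},\dots,X_{w_d}$ is a basis at $z$. Let $\BB(z)$ be the set of coordinatewise minimal sums, and put $\BB(K)=\bigcup_{z\in K}\BB(z)$.
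\end{defn}

Under H\"ormander's condition the regular points form a dense open set (see Lemma \ref{brackets}).

\begin{thm}\label{main}
Let $K\subset Z$ be a compact set of regular points and let $\eps>0$. If $\Omega\subset K$ is a finite set of incidences involving $m=|\pi_2\Omega|$ points and $n=|\pi_1\Omega|$ curves, then
\begin{equation}\label{mainbound}
|\Omega|\lesssim (mn)^\eps\Big(m+n+\sum_{b\in\BB(K)}\big(m^{b_2}n^{b_1}\big)^{\frac1{b_1+b_2-1}}\Big).
\end{equation}
The implicit constant depends only on the family, $K$ and $\eps$.
\end{thm}

\begin{rem}
Tao and Wright bound the measure of $\Omega$ by powers of the measures of $\pi_1\Omega$ and $\pi_2\Omega$, with exponents arbitrarily close to $b_i/(b_1+b_2-1)$. Theorem \ref{main} is local, as theirs is. Unlike theirs, it excludes the points that are not regular. Its constant is not effective.
\end{rem}

When $d=2$ we have $b=(2,2)$, which gives the Szemer\'edi--Trotter exponents. The next cases are as follows.

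\begin{cor}[Three dimensions]\label{cor3}
If $d=3$, then $|\Omega|\lesssim(mn)^\eps\big(m^{1/2}n^{2/3}+m^{2/3}n^{1/2}+m+n\big)$.
\end{cor}

\begin{cor}[Equally many points and curves]\label{corQ}
Let $Q=\min_{b\in\BB(K)}(b_1+b_2)$. If $m\le n$, then $|\Omega|\lesssim n^{Q/(Q-1)+\eps}$. For every family we have $Q\ge7,10,14$ when $d=3,4,5$, and $Q\ge(1-o(1))\,d\log_2d$ in general.
\end{cor}

For translates of a fixed arc, the points may lie anywhere.

\begin{cor}[Translates]\label{cortrans}
Let $I\subset\FF$ be a compact interval or disc. Let $\gamma$ be a smooth map from a neighborhood of $I$ to $\FF^d$, with $\gamma',\dots,\gamma^{(d)}$ linearly independent on $I$. Put $D=d(d+1)/2$ and $q=D-d+1$. Then any $m$ points and $n$ translates of $\gamma(I)$ have
\[
\lesssim(mn)^\eps\big((m^dn^q)^{1/D}+(m^qn^d)^{1/D}+m+n\big)
\]
incidences. Moreover, there is $k=k(d,\eps)$ such that the $k$-fold sumset of any finite $S\subset\gamma(I)$ has $\gtrsim|S|^{D-\eps}$ elements.
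\end{cor}

As functions of $\BB$, the exponents in \eqref{mainbound} cannot be improved in general.

\begin{prop}\label{sharp}
Let $Z$ be a simply connected nilpotent Lie group of dimension at least three, and let $M_i=Z/\exp(\FF X_i)$. Suppose that its Lie algebra is generated by $X_1,X_2$, is defined over $\mathbb Q$ together with them, and is graded by the length of words. Let $K$ be a compact neighborhood of the identity. Then $K$ contains $\gtrsim n^{Q/(Q-1)}$ incidences between $n$ points and $n$ curves. If the algebra is graded by $\deg$, then $\BB(K)$ has one element, and its term in \eqref{mainbound} is attained up to a constant whenever it exceeds $m+n$.
\end{prop}

Free nilpotent groups give the smallest possible $Q$, and translates of $(t,t^2,\dots,t^d)$ give $Q=D+1$. An individual family may have fewer incidences, as real unit circles do \cite{OAI}.

\subsection{Previous work}
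Solymosi and Tao \cite{SolTao} proved the Szemer\'edi--Trotter bound, with an $\eps$ loss, for transverse varieties in any dimension. Lewko \cite{Lewko} and Miao and Xie \cite{MX} recently proved the planar theorem by algebraic methods that work over arbitrary fields.

For lines in $\RR^3$, with few in any plane, Guth and Katz \cite{GK} obtained the main term $m^{1/2}n^{3/4}$. Sharir, Sheffer and Solomon \cite{SSS} treated algebraic curves in $\RR^d$ under non-concentration hypotheses. For curves with two degrees of freedom and $m=n$, their main term is $n^{1+1/(d+1)+\eps}$. For certain three-parameter algebraic families in $\RR^3$, Sharir, Solomon and Zlydenko \cite{SSZ} obtained the main term $m^{3/5}n^{3/5}$; see also \cite{SS}. Those results are global, and the first two allow families with more parameters. In our setting, Corollary \ref{corQ} replaces the exponents $6/5$ and $1+1/(d+1)$ by $7/6$ and $1+O(1/(d\log d))$.

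On the analytic side, \cite{TW} builds on Christ's work on the moment curve \cite{Christ}. F\"assler, Orponen and Pinamonti \cite{FOP} connected planar incidences with the Loomis--Whitney inequality in the Heisenberg group. Huang, Stovall and Tammen \cite{HST} studied incidences among flows of vector fields as a discrete counterpart of such inequalities. Dendrinos, Hughes and Vitturi \cite{DHV} proved $\ell^p$-improving bounds for integer points on polynomial curves.

\subsection{Proof sketch}
Pick an incidence $z\in\Omega$ at random. It carries $H=\log|\Omega|$ bits of information. Typically $h_1=\log(|\Omega|/n)$ bits remain once its curve is known, and $h_2=\log(|\Omega|/m)$ remain once its point is known. The theorem says that $H\ge b_1h_1+b_2h_2$ for some $b\in\BB(K)$, up to small errors, provided $h_1$ and $h_2$ are not too small.

We reveal $z$ gradually, by naming the box that contains it in a grid of boxes with side $r^{(\deg w)_1}s^{(\deg w)_2}$ in the direction $X_w$. Suppose that we shrink $r$ and keep $s$ fixed. Then each bit revealed about the position of the point on its curve should reveal $b_1$ bits about $z$. For lines in the plane $b_1=2$, because we can slide along the given line or first turn and then slide, and these two motions are independent.

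There are two difficulties. First, a finite set has no preferred scales. Its gaps may be arbitrarily small and may differ from point to point. In Section \ref{scales} we show that an efficient configuration nevertheless has a window of scales, shared by all of its points, across which information is released continuously. Second, the angles through which we can turn depend on $z$ in an unknown way. In Section \ref{groups} we fix them to low precision, once and for all, at a small cost in information. The motions along $X_1$ from the turned positions then generate a Lie algebra of smaller nilpotency class, and we induct. Section \ref{finish} applies this to $Z$.

\subsection{Major tools and techniques}
We measure information by Hrushovski's coarse dimension \cite{Hr}, which Bays and Breuillard \cite{BB} used for Elekes--Szab\'o problems. The boxes are the Carnot--Carath\'eodory balls of \cite{NSW,TW}. Moving repeatedly along fibers is Christ's method \cite{Christ}, and the induction on class is a form of Lazard elimination. Adding up information over scales is familiar from fractal geometry \cite{Hochman}. Lemma \ref{numbers} adapts the dyadic decomposition used in \cite{BCSTT} and the heavy path decomposition of \cite{SlT}. We use neither polynomial partitioning nor the crossing lemma.

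\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le cB$ for a standard constant $c$, and $A\approx B$ if $A\lesssim B\lesssim A$. For nonstandard numbers, $A\ll B$ means that $A/B$ is infinitesimal. The vector $(1,\dots,1)$ is denoted by $\one$.

\section{Preliminaries}
\subsection{Brackets and coordinates}
\begin{lem}\label{brackets}
Near a regular point, $X_1,X_2,X_{12}$ are independent, and every $X_w$ is a smooth linear combination of fields $X_{w'}$ with $w'\in W$ and $\deg w'\le\deg w$.
\end{lem}
\begin{proof}
If $X_1,X_2,X_{12}$ were dependent, then by constant rank $X_1,X_2$ would span an involutive distribution of rank at most two. It would contain every $X_w$, which is impossible.

Let $w$ have length greater than $d$. We may assume that its last two letters differ. Write $w_l$ for its suffix of length $l$. The fields $X_1,X_2,X_{w_2},\dots,X_{w_{d+1}}$ are dependent. By constant rank, the first one that depends on its predecessors is a smooth combination of them. Applying the remaining brackets expresses $X_w$ through shorter words of degree at most $\deg w$. Now induct on the length.
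\end{proof}

The second argument works wherever the ranks are locally constant, which is a dense open set. So under H\"ormander's condition every point of that set is regular.

Fix a regular point $z_0$. Choose local coordinates $u$ on $M_2$ and $v$ on $M_1$ with $X_1u\ne0$ and $X_2v\ne0$. They parametrize the nearby fibers of $\pi_1$ and $\pi_2$ respectively. By Lemma \ref{brackets}, we can choose another coordinate $y$ on $M_2$ so that the slope $X_1y/X_1u$ has nonzero $X_2$-derivative. A curve $\xi\in M_1$ projects to a graph $y=f(\xi,u)$.

Suppose that two curves $\xi,\xi'$ pass through a common point with first coordinate $u$, and that both incidences are close to $z_0$. Then $\Delta(t)=f(\xi',t)-f(\xi,t)$ satisfies
\begin{equation}\label{turn}
\Delta(u)=0,\qquad \Delta'(t)=(c+o(1))\big(v(\xi')-v(\xi)\big)\quad\text{for $t$ near $u$},
\end{equation}
with a constant $c\ne0$. The same holds with the roles of points and curves exchanged.

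\subsection{Coarse dimension}
We work in a nonstandard extension of a universe $\mathcal U$, saturated for families of size $|\mathcal U|$. Fix an infinite number $N$. A \emph{base} is a set $C$ of at most $|\mathcal U|$ internal objects, including $N$. An object is \emph{definable} over $C$ if it is the value of a standard function at a finite tuple from $C$. In particular, internal constructions that involve choices can be made definably. We write $a\equiv_Ca'$ if $a$ and $a'$ lie in the same $C$-definable sets. Put
\[
\delta(a/C)=\inf\big\{\st(\log|A|/\log N): a\in A,\ A\text{ hyperfinite and $C$-definable}\big\}.
\]
We usually suppress the base, writing $\delta(a/b)$ for $\delta(a/C\cup\{b\})$. All objects whose dimension we use have finite dimension.

We need the following facts; see \cite{Hr} and \cite[Section 2.1]{BB}. Our definable sets are closed under counting, and saturation replaces the countability assumed there.
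\begin{itemize}
\item Enlarging the base does not increase $\delta$, and $\delta(a,b)=\delta(a/b)+\delta(b)$.
\item A nonempty definable hyperfinite set $A$ has a \emph{generic} element, meaning one with $\delta(a)=\st(\log|A|/\log N)$.
\item If $C\subset C'$, there is $a'\equiv_Ca$ with $\delta(a'/C')=\delta(a/C)$. When $a\in C'$, we call $a'$ an \emph{independent copy} of $a$ over $C$.
\item If $a\equiv_Ca'$, then for every $b$ there is $b'$ with $(a,b)\equiv_C(a',b')$.
\end{itemize}

We say that $b$ \emph{determines} $a$ if $\delta(a/b)=0$. This relation is transitive. It holds if $b$ leaves only $O(\log N)$ possibilities for $a$. Two objects are \emph{equivalent} if each determines the other. By additivity, an object determined both by $a$ and by an independent copy of $a$ has dimension zero.

\subsection{Comparing two numbers}
A \emph{scale} is a number $2^j$ with $j\in{}^*\mathbb Z$. For $x\ne0$, let $\langle x\rangle$ be the largest scale that is at most $|x|$. Let $[x]_\rho$ be the dyadic interval or square of side $\rho$ containing $x\in{}^*\FF$. It determines $\rho$. It is determined by $\rho$ together with any $x'$ such that $|x-x'|\lesssim\rho$.

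\begin{lem}\label{numbers}
\textup{(a)} If $x\le x'$ are real, some $c\in[x,x']$ is determined by $x$ and is also determined by $x'$. If $x,x'$ are both scales, or both integers, then $c$ can be taken of the same kind.

\textup{(b)} Let $x\ne x'$ and $\rho=\langle x-x'\rangle$. After possibly exchanging $x$ and $x'$, the scale $\rho$ is determined by $x$, and by $[x]_{\rho'}$ for every scale $\rho'\lesssim\rho$.
\end{lem}
\begin{proof}
Let $A$ be a definable set of $N^{O(1)}$ numbers, of the relevant kind, that contains $x$ and $x'$.

(a) Index $A$ in increasing order. Let $c$ be the element of $A\cap[x,x']$ whose index is divisible by the largest power $2^j$. No other index in this range is a multiple of $2^j$, so $c$ can be recovered from $j$ and either endpoint. There are $O(\log N)$ choices of $j$.

(b) The discs $D(x,\rho/3)$ and $D(x',\rho/3)$ are disjoint. Suppose that the first contains no more points of $A$ than the second. If $|x_0-x|\le\rho/12$, then
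\[
|A\cap D(x_0,3\rho)|\ge2|A\cap D(x_0,\rho/4)|>0.
\]
For a given $x_0$, this holds for only $O(\log N)$ scales $\rho$. Take $x_0$ to be $x$, or a corner of $[x]_{\rho'}$ when $\rho'\le\rho/32$. The case $\rho'\approx\rho$ is trivial.
\end{proof}

\section{Proof of Theorem \ref{main}, step one: finding a window of scales}\label{scales}
\subsection{Initial reductions}
For $a\in(0,\infty)^2$, put $V(a)=\min_{b\in\BB(K)}b\cdot a$. Let $H(a)$ be the infimum of the numbers $H$ with the following property. For every $\eta>0$ there are arbitrarily large $N$ and nonempty finite sets $\Omega\subset K$ such that
\[
|\Omega|\le N^{H+\eta},\qquad |\Omega|\ge N^{a_i-\eta}|\pi_i\Omega|\quad(i=1,2).
\]
The infimum is attained if it is finite. The function $H(a)$ is nondecreasing and homogeneous of degree one.

It suffices to prove that $H(a)\ge V(a)$. Indeed, $(\pi_1,\pi_2)$ is an immersion near $K$, so $|\Omega|\lesssim mn$. A sequence of counterexamples to \eqref{mainbound} therefore has $N=|\Omega|\to\infty$, and the numbers $\alpha_i=|\Omega|/|\pi_i\Omega|$ satisfy $\alpha_i\gtrsim N^\eps$ and $\alpha_1^{b_1}\alpha_2^{b_2}\gtrsim N^{1+\eps}$ for every $b\in\BB(K)$. A limit point $a$ of $(\log\alpha_i/\log N)_i$ has $H(a)\le1<V(a)$.

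Suppose that $H(a)<\infty$. Take $N$ and $\Omega$ as in its definition, with $N$ infinite and $\eta$ infinitesimal. Put them in the base $C$, and let $z\in\Omega$ be generic. Write
\[
\xi_i=\pi_i(z),\qquad H=\delta(z)\le H(a),\qquad h_i=\delta(z/\xi_i)\ge a_i .
\]
Let $z_0\in K$ be the standard part of $z$. Every copy of $z$ is infinitesimally close to $z_0$, and we may restrict $\Omega$ to a coordinate neighborhood of $z_0$. We abbreviate $u(\xi_2)$ to $u$ and $v(\xi_1)$ to $v$.

\begin{prop}\label{step}
There is $\theta\in(0,1)$ such that, for every $\eta>0$, some base $C'\supset C$ satisfies
\[
\delta(z/C')\le H-\theta V(a),\qquad \delta(z/\xi_i,C')\ge h_i-\theta a_i-\eta\quad(i=1,2).
\]
\end{prop}

This implies the theorem. Choose $C'$-definable sets $A\ni z$ and $A_i\ni\xi_i$ that nearly attain the dimensions of $z$ and $\xi_i$ over $C'$. The set ${}^*K\cap A\cap\pi_1^{-1}A_1\cap\pi_2^{-1}A_2$ is definable and contains $z$, so it has size at least $N^{\delta(z/C')-o(1)}$. By transfer, $H((1-\theta)a-\eta\one)\le H(a)-\theta V(a)$ for all small $\eta$. Homogeneity and monotonicity now give $(1-\theta)H(a)\le H(a)-\theta V(a)$, which is the desired inequality.

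The rest of this section is symmetric in the indices $1$ and $2$, and we prove each statement for one of them.

\subsection{Discs on a fiber}
Let $\Omega_1=\Omega\cap\pi_1^{-1}(\xi_1)$. Then $|\Omega_1|=N^{h_1+o(1)}$, since a larger size would force $\delta(\xi_1)<H-h_1$. Identify $\Omega_1$ with its set of $u$-coordinates. For $0<\theta<h_1$ and $x\in\Omega_1$, let $R_\theta(x)$ be the least scale $R$ for which the closed disc $D(x,R)$ contains at least $N^{h_1-\theta}$ points of $\Omega_1$. Define $S_\tau$ in the same way on the fiber over $\xi_2$.

\begin{lem}\label{discs}
The following hold over any base for which $\delta(z/\xi_1)=h_1$.

\textup{(a)} For standard $k$, a disc of radius $k\rho$ contains $O(N^{h_1-\theta})$ points $x\in\Omega_1$ with $R_\theta(x)\ge\rho/k$.

\textup{(b)} There is $c$ with $\delta(c/\xi_1)\le\theta$ and $|u-c|\le2R_\theta(z)$.

\textup{(c)} If $\theta<\theta'$, there is $z'\equiv_{\xi_1}z$ with $R_{\theta'}(z')\ll|u-u'|\lesssim R_\theta(z)$.
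\end{lem}
\begin{proof}
(a) Cover the disc by $O(1)$ discs of diameter $\rho/(2k)$. Any of these that contains such a point has fewer than $N^{h_1-\theta}$ points of $\Omega_1$.

(b) Run through the discs $D(x,R_\theta(x))$ in order of increasing radius, keeping each one that misses those already kept. At most $N^{\theta+o(1)}$ are kept, and the center of one of them serves as $c$.

(c) Let $z'$ be an independent copy of $z$ over $(\xi_1,c)$. We are free to exchange $z$ and $z'$. We have $\delta(z'/z)\ge h_1-\theta$ and $|u-u'|\le2R_\theta(z)+2R_\theta(z')$.

Suppose that $R_\theta(z')\ll R_\theta(z)$. Since $R_\theta(z)\lesssim R_\theta(z')+|u-u'|$, we get $|u-u'|\approx R_\theta(z)$, and we are done. So we may assume that $R_\theta(z)\approx R_\theta(z')$ and that $R_{\theta'}(z')\le R_{\theta'}(z)$. If $|u-u'|\lesssim R_{\theta'}(z')$, then either $|u-u'|\le R_{\theta'}(z)/2$, or $|u-u'|\approx R_{\theta'}(z')\approx R_{\theta'}(z)$. The definition of $R_{\theta'}$ in the first case, and (a) in the second, give $\delta(z'/z)\le h_1-\theta'$. This is a contradiction.
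\end{proof}

The next lemma says that the points on a curve cannot resemble a geometric progression.

\begin{lem}\label{nolac}
If $c\ne u$ and $\delta(c)<\infty$, then $\langle u-c\rangle$ is determined by $(\xi_1,c)$.
\end{lem}
\begin{proof}
Suppose not, and put $\rho=\langle u-c\rangle$. Then $\rho$ is infinitesimal, and by Lemma \ref{numbers}(b) it is determined by $u$. Each real coordinate of $c$ lies within $2\rho$ of the corresponding coordinate of $u$. Apply Lemma \ref{numbers}(a) to each of these inequalities. We obtain a box containing $c$, of diameter $\lesssim\rho$, that is determined by $c$ and by $u$. Its diameter is $\ll\rho$, for otherwise $c$ would determine $\rho$.

Add a corner $c_0$ of this box to the base. Then $\delta(z/\xi_2)$ is still $h_2$. Replace $\rho$ by the comparable scale $\langle u-c_0\rangle$. We have $\gamma:=\delta(\rho/\xi_1)>0$.

Put $A_0=f(\xi_1,c_0)$ and $A_1=\partial_uf(\xi_1,c_0)$, and let $\lambda_0=\rho$ and $\lambda_1=1$. By \eqref{turn}, every $z'\equiv_{\xi_2}z$ satisfies
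\[
|A_k-A_k'|\approx\lambda_k|v-v'|\qquad(k=0,1).
\]
Let $\mathcal A_k$ be the set of values of $A_k$ as the curve ranges over $\pi_1\Omega$. Define
\[
m_k(\tau)=\sup_{j\in\mathbb N}\ \st\frac{\log|\mathcal A_k\cap D(A_k,j\lambda_kS_\tau(z))|}{\log N}.
\]
These functions are bounded and nonincreasing. So there are $\tau<\tau'$ with $m_k(\tau)-m_k(\tau')<\gamma/2$ for both $k$. Take $z'\equiv_{\xi_2}z$ with $S_{\tau'}(z')\ll|v-v'|\lesssim S_\tau(z)$, as in Lemma \ref{discs}(c), and let $t_k=\langle A_k-A_k'\rangle$.

Fix $\eta>0$. The disc $D(A_k,4t_k)$ contains at most $N^{m_k(\tau)+\eta}$ points of $\mathcal A_k$. The annulus $t_k/2\le|x-A_k|\le4t_k$ contains $D(A_k',t_k/2)$, so it has at least $N^{m_k(\tau')-\eta}$ points of $\mathcal A_k$. Annuli of different scales have bounded overlap. Hence, given $\xi_1$, only $O(N^{m_k(\tau)-m_k(\tau')+2\eta})$ scales have both properties. Thus $\delta(t_k/\xi_1)<\gamma/2$. Since $\rho\approx t_0/t_1$, this contradicts the definition of $\gamma$.
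\end{proof}

\begin{lem}\label{rho}
There are infinitesimal scales $\rho_\theta$, $0<\theta<h_1$, with the following properties, where $u_\theta=[u]_{\rho_\theta}$.

\textup{(a)} $u_\theta$ is determined by $u$, and by $[u]_\rho$ for every scale $\rho\lesssim\rho_\theta$.

\textup{(b)} $\delta(u_\theta/\xi_1)=\theta$.

\textup{(c)} If $\theta<\theta'$, then $\rho_{\theta'}\ll\rho_\theta$.
\end{lem}
\begin{proof}
Take $c$ from Lemma \ref{discs}(b), and let $e=(c,\langle u-c\rangle)$. By Lemma \ref{nolac}, $\delta(e/\xi_1)\le\theta$. Let $z'$ be an independent copy of $z$ over $(\xi_1,e)$, and put $\rho_\theta=\langle u-u'\rangle$. Then $\rho_\theta\lesssim|u-c|\lesssim R_\theta(z)$. Since $z$ and $z'$ may be exchanged, Lemma \ref{numbers}(b) lets us assume (a).

By Lemma \ref{nolac}, $\rho_\theta$ is determined by $z$ and by $z'$, and therefore so is $u_\theta$. Independence gives $\delta(u_\theta/\xi_1,e)=0$, so $\delta(u_\theta/\xi_1)\le\theta$. Conversely, Lemma \ref{discs}(a) gives $\delta(z/\xi_1,u_\theta)\le h_1-\theta$. This proves (b). Finally, if $\rho_\theta\lesssim\rho_{\theta'}$, then $u_\theta$ determines $u_{\theta'}$ by (a), and so $\theta'\le\theta$.
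\end{proof}

Let $\sigma_\tau$ and $v_\tau=[v]_{\sigma_\tau}$ be the corresponding objects for the other fiber. Put $\ell_1(\theta)=\log_2(1/\rho_\theta)$ and $\ell_2(\tau)=\log_2(1/\sigma_\tau)$. Note that $\xi_2$ determines $\ell_1(\theta)$, and $\xi_1$ determines $\ell_2(\tau)$.

\subsection{Gaps between scales}
Each long gap between scales on a curve lets us reuse the information carried by directions.

\begin{lem}\label{gain}
Let $\theta_0<\dots<\theta_k$ lie in $(0,h_1)$, and let $\tau\le\tau_1,\dots,\tau_k$ lie in $(0,h_2)$. Suppose that $\ell_2(\tau_j)-\ell_2(\tau)\le\ell_1(\theta_j)-\ell_1(\theta_{j-1})$ for $1\le j\le k$. Then $\sum_j(\tau_j-\tau)\le2H$.
\end{lem}
\begin{proof}
By Lemma \ref{numbers}(a), there are scales $\lambda_j$, determined by $\xi_1$ and by $\xi_2$, with
\[
\rho_{\theta_j}/\rho_{\theta_{j-1}}\le\lambda_j\le\sigma_{\tau_j}/\sigma_\tau .
\]
Put $s=\sigma_\tau$. Add to the base the $\lambda_j$ and the dyadic cube of side $s$ in $M_1$ that contains $\xi_1$. These objects are determined by $\xi_1$, so Lemma \ref{rho} remains true for the $u_\theta$. Given $\xi_2$, they are equivalent to $v_\tau$. Hence
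\begin{equation}\label{slopes}
\delta([v]_{s\lambda_j}/\xi_2)\ge\tau_j-\tau .
\end{equation}

Let $\xi^0$ be a corner of the cube, and put $y^*=y-f(\xi^0,u)$. Along the curve $\xi_1$, the function $y^*$ has derivative $O(s)$ in $u$. So $\kappa_\theta=(u_\theta,[y^*]_{s\rho_\theta})$ is determined by $(\xi_1,u_\theta)$. It is also determined by $\xi_2$, and by $\kappa_{\theta'}$ for any $\theta'>\theta$. We claim that
\begin{equation}\label{gainclaim}
\delta(\kappa_{\theta_j}/\kappa_\theta)\ge\tau_j-\tau\qquad\text{whenever }\theta<\theta_{j-1}.
\end{equation}
Summing \eqref{gainclaim} over even and odd $j$ separately proves the lemma, since $\delta(\kappa_{\theta_k})\le H$.

Take an independent copy of $(z,\rho_{\theta_{j-1}},\rho_{\theta_j})$ over $(\xi_1,\kappa_\theta)$, and mark it with primes. By Lemma \ref{nolac} applied to $z'$, the scale $\rho=\langle u-u'\rangle$ is determined by $z$. If $\rho\lesssim\rho'_{\theta_{j-1}}$, then $z$ determines $[u']_\rho$ and hence $u'_{\theta_{j-1}}$. But independence gives $\delta(u'_{\theta_{j-1}}/z)=\theta_{j-1}-\theta>0$. Therefore $\rho'_{\theta_{j-1}}\ll\rho$, and so $\rho'_{\theta_j}\ll\lambda_j\rho$.

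Let $\tilde u$ be a corner of $u'_{\theta_j}$, so that $|\tilde u-u|\approx\rho$. From $\kappa'_{\theta_j}$ we know $f(\xi_1,\tilde u)$ to within $O(s\lambda_j\rho)$. By \eqref{turn}, this information and the point $\xi_2$ give $v$ to within $O(s\lambda_j)$. Thus, by \eqref{slopes},
\[
\delta(\kappa_{\theta_j}/\kappa_\theta)=\delta(\kappa'_{\theta_j}/\kappa_\theta)\ge\delta(\kappa'_{\theta_j}/\xi_2)\ge\tau_j-\tau.\qedhere
\]
\end{proof}

For a positive infinite integer $L$ and a standard $t\ge0$, write $\varpi^t=2^{-\lfloor tL\rfloor}$.

\begin{prop}[The window]\label{window}
There is $\theta^*>0$ with the following property. For every $\eta\in(0,\theta^*)$ there is a base $C_0\supset C$, containing a positive infinite integer $L$ and infinitesimal scales $r,s$, such that $\delta(z/\xi_i,C_0)=h_i-\eta$ for $i=1,2$. Moreover, the functions
\[
\varphi_1(t)=\delta([u]_{r\varpi^t}/\xi_1,C_0),\qquad\varphi_2(t)=\delta([v]_{s\varpi^t}/\xi_2,C_0)
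\]
are continuous on intervals $[0,T_1)$ and $[0,T_2)$, vanish at $0$, and tend to $\theta^*-\eta$ at $T_1$ and $T_2$.
\end{prop}
\begin{proof}
Call the numbers $\ell_i(\theta')-\ell_i(\theta)$ with $\theta<\theta'$ \emph{lengths}. They are positive and infinite. Given a length $L$, the relation $|\ell_i(\theta')-\ell_i(\theta)|\lesssim L$ divides $(0,h_i)$ into intervals, which we call $L$-classes. Let $n_i(L)$ be their number.

By Lemma \ref{gain}, if one index has an $L$-class of measure $\alpha>0$, then the other index has at most $1+2H/\alpha$ classes. Some class has positive measure, because $L$ is a length. Applying the bound twice shows that $n_1(L)$ and $n_2(L)$ are finite. It also shows that their ratio is bounded above and below in terms of $H,h_1,h_2$.

We claim that there is no infinite sequence of lengths $L_1\gg L_2\gg\cdots$. If there were, then $n_1(L_j)+n_2(L_j)$ would be strictly increasing, and so $\nu_j=n_1(L_j)$ would tend to infinity. Put $\nu_0=1$. Fix $k$, and choose one point from each $L_k$-class in $(0,h_1)$. Among the differences of $\ell_1$ at consecutive chosen points, exactly $\nu_j-1$ are $\gg L_j$, for each $j\le k$. Let $g_j(\tau)$ be the distance from $\tau\in(0,h_2)$ to the right end of its $L_j$-class. Lemma \ref{gain} gives
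\[
\sum_{j\le k}(\nu_j-\nu_{j-1})\,g_j(\tau)\le2H .
\]
By Cauchy--Schwarz, $\int g_j\ge h_2^2/(2n_2(L_j))\gtrsim1/\nu_j$, uniformly in $j$. Thus $\sum_j(\nu_j-\nu_{j-1})/\nu_j$ converges. This is impossible when $\nu_j\to\infty$, which proves the claim.

So there is a length $L$ such that every length is $\gtrsim L$. Choose $\theta^*$ so that $(0,\theta^*]$ lies in one $L$-class for both indices. All lengths coming from $(0,\theta^*]$ are then $\approx L$. Apply Lemma \ref{numbers}(a) to one such length for $\ell_1$ and a large standard multiple of one for $\ell_2$. This replaces $L$ by a comparable integer that is determined by $\xi_1$ and by $\xi_2$.

Take $r=\rho_\eta$ and $s=\sigma_\eta$, and let $C_0=C\cup\{L,r,s,u_\eta,v_\eta\}$. Given $\xi_1$, the new objects are equivalent to $u_\eta$. Hence $\delta(z/\xi_1,C_0)=h_1-\eta$. The function $p(\theta)=\st\big((\ell_1(\theta)-\ell_1(\eta))/L\big)$ is finite and strictly increasing on $[\eta,\theta^*]$. By Lemma \ref{rho}, $\varphi_1(t)\ge\theta-\eta$ if $t>p(\theta)$, and $\varphi_1(t)\le\theta-\eta$ if $t<p(\theta)$. So $\varphi_1+\eta$ is the generalized inverse of a strictly increasing function, and is therefore continuous. Take $T_1=p(\theta^*)$.
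\end{proof}

\section{Interlude: an inequality in nilpotent groups}\label{groups}
\subsection{Staircase paths}
Consider the following data on a product of $k$ intervals: a nondecreasing function $G$; a minimum $\Phi$ of finitely many affine functions with gradients in $\mathbb N^k$; and continuous nondecreasing functions $\varphi_a$ of the individual coordinates, with Stieltjes measures $\mu_a$. Say that $\varphi_a$ is \emph{active} at $t$ if $\varphi_a(t+\eps)>\varphi_a(t)$ for all small $\eps>0$.

Call $(G,\Phi,\varphi)$ \emph{admissible} if
\begin{equation}\label{adm}
G(t')-G(t)\ge\beta\big(\varphi_i(t_i')-\varphi_i(t_i)\big)
\end{equation}
whenever the following three conditions hold: $t'$ comes from $t$ by increasing the $i$th coordinate; $\Phi$ has slope at least $\beta\in\mathbb N$ between $t$ and $t'$; and $\varphi_a$ is active at $t_a$ for every $a\ne i$.

\begin{lem}\label{stairs}
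Let $(G,\Phi,\varphi)$ be admissible, let $p\le q$, and let $V\geq0$. Let $\lambda_a\le\mu_a$ be a measure on $[p_a,q_a]$ of mass $\alpha_a>0$. For $0<\theta<1$, put
\[
c_a(\theta)=\sup\{t\in[p_a,q_a]:\lambda_a[p_a,t]\le\theta\alpha_a\}.
\]
Suppose that, for almost every $\theta$, each affine function attaining the minimum $\Phi(c(\theta))$ has a gradient $b$ with $b\cdot\alpha\ge V$. Then $G(q)-G(p)\ge V$.
\end{lem}
\begin{proof}
Each $c_a$ is strictly increasing, and $\varphi_a$ is active at its values. For small $o\in\RR^k$, let $c^o(\theta)=(c_a(\theta+o_a))_a$. Call $\theta$ \emph{good} if $c^o$ is continuous at $\theta$, exactly one of the affine functions attains the minimum at $c^o(\theta)$, and its gradient satisfies $b\cdot\alpha\ge V$.

For fixed $\theta$, strict monotonicity shows that two distinct affine functions agree at $c^o(\theta)$ only for a null set of $o$. Also $c^o(\theta)\to c(\theta)$ as $o\to0$, for almost every $\theta$. Given $\eta>0$, Fubini's theorem therefore provides an $o$ for which the good $\theta$ have measure greater than $1-\eta$.

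Follow $c^o$ in steps of size $\epsilon$ in $\theta$, changing the coordinates one at a time within each step. For a fixed good $\theta$ and small $\epsilon$, the function $\Phi$ is affine on the box spanned by the step containing $\theta$. By \eqref{adm}, this step increases $G$ by at least $\epsilon\,b\cdot\alpha\ge\epsilon V$. No step decreases $G$. Let $\epsilon\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Lattices and systems}
Fix a base containing $L$. Let $\ff$ be a standard nilpotent Lie algebra over $\FF$, regarded as a group under the Baker--Campbell--Hausdorff product. Let $\OO\subset{}^*\FF$ be the ring of finite numbers. It is a valuation ring containing $\FF$.

A \emph{lattice} is the $\OO$-span of a basis of ${}^*\ff$ that is closed under brackets. It is a subgroup. An ideal of a lattice is a normal subgroup, and its additive and multiplicative cosets agree. From now on $\langle\cdots\rangle$ denotes the Lie $\OO$-algebra generated by some vectors. For lattices $M'\subset M$, put $|M:M'|=\st(L^{-1}\log_2|\det|^{-1})$, where $\det$ is the determinant of a basis of $M'$ in a basis of $M$.

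Let $M$ be a lattice with a definable basis, and let $B$ be the unit ball in that basis. Choose a maximal definable set of \emph{centers} such that $x^{-1}x'\notin B$ for distinct centers. Let $[g]_M$ be a center with $g\in[g]_MB$, chosen definably. The group law has finite coefficients in this basis, so a bounded part of a coset contains finitely many centers. Thus $[g]_M$ is determined by any element of $gM$.

\begin{defn}
A \emph{system} consists of the following objects.
\begin{itemize}
\item A definable lattice $\nn$ and definable vectors $Y_1,\dots,Y_k$ such that $[Y_a,\nn]\subset\nn$, and $\varpi^c\langle Y_1,\dots,Y_k\rangle\subset\nn$ for some standard $c$.
\item An element $g\in{}^*\ff$ and, for each $a$, an object $\zeta_a$, a number $x_a\in\OO$, and an element $\gamma_a$ definable from $\zeta_a$, such that
\begin{equation}\label{leaf}
g\in\gamma_a\cdot(x_aY_a)\cdot\nn .
\end{equation}
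\end{itemize}
We require all these objects to have finite dimension, and $\varphi_a(t)=\delta([x_a]_{\varpi^t}/\zeta_a)$ to be continuous on some interval $[0,T_a)$.
\end{defn}

For a system, define
\begin{gather*}
\Lambda(t)=\nn+\langle\varpi^{t_1}Y_1,\dots,\varpi^{t_k}Y_k\rangle,\qquad\Phi(t)=|\Lambda(0):\Lambda(t)|,\\
G_0(t)=\delta([g]_{\Lambda(t)}),\qquad G(t)=\lim_{\eps\downarrow0}G_0(t+\eps\one).
\end{gather*}
The lattice $\Lambda(t)$ is spanned by $\nn$ and finitely many brackets, each scaled by a power of $\varpi$ that is linear in $t$. Any choice of these spanning vectors with maximal determinant is a basis. So $\Phi$ is a minimum of affine functions with gradients in $\mathbb N^k$.

\begin{prop}\label{core}
For every system, $(G,\Phi,\varphi)$ is admissible.
\end{prop}
\begin{proof}
We induct on an upper bound $\sigma\ge1$ for the nilpotency class of $\langle Y_1,\dots,Y_k\rangle$, and for fixed $\sigma$ on $k$. In proving \eqref{adm} we may cut the segment into pieces. We may also discard arbitrarily short pieces, since $G$ is monotone and $\varphi_i$ is continuous.

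\smallskip\noindent\emph{Step 1: one generator.}
Let $k=1$. The slopes of $\Phi$ are $0$ or $1$, so assume that $\beta=1$. For $\tau<t'$, the slope condition means that $yY_1\in\Lambda(\tau)$ only if $|y|\lesssim\varpi^\tau$. By \eqref{leaf}, $[g]_{\Lambda(\tau)}$ and $[x_1]_{\varpi^\tau}$ are then equivalent given $\zeta_1$. Hence $G_0(\tau')-G_0(\tau)\ge\varphi_1(\tau')-\varphi_1(\tau)$ for $\tau\le\tau'<t'$, and \eqref{adm} follows.

\smallskip\noindent\emph{Step 2: redundant generators.}
Let $k\ge2$. For $j\ne i$, put
\[
\Lambda^j(t)=\nn+\sum_{a\ne j}\OO\varpi^{t_a}Y_a+[\Lambda(t),\Lambda(t)].
\]
Call $j$ \emph{redundant} at $t$ if $\varpi^{t_j+\eps}Y_j\in\Lambda^j(t)$ for every $\eps>0$. This happens on an initial part of the segment.

Suppose that $j$ is redundant at $t$, and let $\Lambda'$ be the lattice obtained from $\Lambda=\Lambda(t)$ by deleting the generator $Y_j$. Then $\varpi^\eps\Lambda\subset\Lambda'+[\Lambda,\Lambda]$ for every $\eps>0$. Substituting this inclusion into itself and using nilpotency gives $\varpi^\eps\Lambda\subset\Lambda'$ for every $\eps>0$. So deleting $Y_j$ changes neither $G$ nor the increments of $\Phi$ on this part of the segment, and induction on $k$ applies there.

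We may therefore assume that no $j\ne i$ is redundant at $t$. We may also assume that $t=0$. To arrange this, replace $Y_a$ by $\varpi^{t_a}Y_a$, adjoin $[x_a]_{\varpi^{t_a}}$ to $\zeta_a$, and translate and rescale $x_a$ accordingly. Write $\ell=t_i'$ and $Y=Y_i$, and let $\Lambda_\tau$ be the lattice at the point of the segment with $i$th coordinate $\tau$.

Since $\Lambda_0=\Lambda^j(0)+\OO Y_j$ and $j$ is not redundant, every sufficiently small $\eps_0>0$ has the following property:
\begin{equation}\label{primitive}
j\ne i,\quad y\in\OO,\quad yY_j\in\nn+\varpi^{\eps_0}\Lambda_0\qquad\Longrightarrow\qquad|y|\lesssim\varpi^{\eps_0}.
\end{equation}

\smallskip\noindent\emph{Step 3: a tree of turns.}
Fix a small $\eta>0$. Choose $\eps_0$ satisfying \eqref{primitive}, with $\eps_0\dim\ff<\eta$ and $G_0(\eps_0\one)\le G(0)+\eta$. Choose $\eps_1>0$ with $A\eps_1\le\eps_0/2$, where $A\ge1$ is a constant depending only on $\sigma$ that appears in Step 4. By activity and continuity, there is $\eps_2\in(0,\eps_1)$ with $\varphi_a(\eps_2)<\varphi_a(\eps_1)$ for all $a\ne i$.

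We build a tree of depth $\sigma-1$ whose nodes are copies, over the base, of the tuple $(g,(\zeta_a,x_a,\gamma_a)_a)$. The root is the original tuple. For each node above the bottom level and each $a\ne i$, attach $\sigma$ children. They are successive independent copies of that node over its own $(\zeta_a,[x_a]_{\varpi^{\eps_2}})$. The number $J$ of nodes depends only on $\sigma$ and $k$.

Label the edge to such a child by the change $y$ in $x_a$. Then $|y|\lesssim\varpi^{\eps_2}$. By independence, the labels of these $\sigma$ edges differ pairwise by $\gg\varpi^{\eps_1}$. Let $g_\nu$ be the group element at the node $\nu$, and let $h_\nu$ be the product of the elements $yY_a$ along the path from the root to $\nu$. By \eqref{leaf},
\[
g_\nu\in g\,h_\nu\,\nn .
\]

All the cells $[g_\nu]_{\Lambda(\eps_2\one)}$ are equivalent to $B=[g]_{\Lambda(\eps_2\one)}$. So the tuple $U=([g_\nu]_{\Lambda(\eps_0\one)})_\nu$ satisfies
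\begin{equation}\label{cost}
\delta(U/B)\le J\big(G_0(\eps_0\one)-G_0(\eps_2\one)\big)\le J\eta .
\end{equation}
Now $\Lambda(\eps_0\one)$ lies in the ideal $\nn+\varpi^{\eps_0}\Lambda_0$ of $\Lambda_0$. Hence $U$ gives each $yY_a$ modulo that ideal. By \eqref{primitive}, $U$ determines a corner $\bar y$ of $[y]_{\varpi^{\eps_0}}$ for every label $y$.

Let $C'$ be the base with $B$, $U$ and all the $\bar y$ adjoined. Define $\bar h_\nu$ like $h_\nu$, using the labels $\bar y$, and put
\[
Y_\nu=\Ad(\bar h_\nu)Y,\qquad\Sigma=\langle Y_a:a\ne i\rangle .
\]
Then $\bar h_\nu$ and $h_\nu$ lie in $\Sigma$ and agree modulo $\varpi^{\eps_0}\Sigma$. Each $Y_\nu$ differs from $Y$ by a sum of brackets. So if $\sigma\ge2$, the $Y_\nu$ generate an algebra of class at most $\sigma-1$. If $\sigma=1$, there is only one $Y_\nu$. In either case the proposition is known for systems with generators $Y_\nu$.

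\smallskip\noindent\emph{Step 4: the new lattices.}
Let $W_l$ be the $\OO$-span of the vectors $\ad(Y_{a_1})\cdots\ad(Y_{a_j})Y$, where $0\le j\le l$ and no index equals $i$. Put
\[
I_\tau=\langle\varpi^\tau W_{\sigma-1}\rangle,\qquad J_\tau=\langle\varpi^\tau Y_\nu:\nu\text{ a node}\rangle\subset I_\tau .
\]
Then $\Sigma$ normalizes $I_\tau$, and $\Lambda_\tau=\nn+\Sigma+I_\tau$.

We claim that, for a subtree of depth $l$, the conjugates of $Y$ along paths from its root span a module containing $\varpi^{A_l\eps_1}W_l$, where $A_l$ depends only on $l$ and $\sigma$. This is clear for $l=0$. By induction, the module contains $\varpi^{A_{l-1}\eps_1}\Ad(\bar yY_a)w$ for all $w\in W_{l-1}$ and for $\sigma$ values of $\bar y$ that are $\varpi^{\eps_1}$-separated. This expression is a polynomial in $\bar y$ of degree less than $\sigma$. Inverting a Vandermonde matrix recovers its coefficients at the cost of a factor $\varpi^{\sigma^2\eps_1}$, which proves the claim.

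It follows that $\varpi^{A\eps_1}I_\tau\subset J_\tau$ for a constant $A=A(\sigma)$. Hence $\varpi^{\eps_0/2}I_\tau\subset J_\tau$. Therefore
\[
M_\tau=\nn+\varpi^{\eps_0}\Sigma+J_\tau
\]
is a lattice, and $\nn+\varpi^{\eps_0}\Lambda_\tau\subset M_\tau\subset\Lambda_\tau$.

The function $\Psi(\tau)=|\Lambda_0:M_\tau|$ is concave and piecewise linear, with integer slopes. It exceeds $|\Lambda_0:\Lambda_\tau|$ by an amount between $0$ and $\eps_0\dim\ff<\eta$. So its average slope on $[\tau,\ell]$ is greater than $\beta-1$ whenever $\tau\le\ell-\eta$. Thus $\Psi$ has slope at least $\beta$ on $[0,\ell-\eta]$.

\smallskip\noindent\emph{Step 5: the information that survives.}
Write $\zeta_\nu,x_\nu,\gamma_\nu$ for the objects of index $i$ at the node $\nu$. The increments of the function $\tau\mapsto\delta([x_\nu]_{\varpi^\tau}/\zeta_\nu,C')$ are at most those of $\varphi_i$. So this function is continuous, and its measure $\mu_\nu$ satisfies $\mu_\nu\le\mu_i$.

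The pair $(\zeta_\nu,[x_\nu]_{\varpi^{\eps_2}})$ determines $B$. By \eqref{cost}, $\mu_i-\mu_\nu$ therefore has mass at most $J\eta$ on $[\eps_2,\ell]$. Let $\lambda=\min_\nu\mu_\nu$, the largest measure below all the $\mu_\nu$. Then
\begin{equation}\label{survive}
\lambda[\eps_2,\ell-\eta]\ge\mu_i[\eps_2,\ell-\eta]-J^2\eta .
\end{equation}

\smallskip\noindent\emph{Step 6: the induction.}
Cut $[\eps_2,\ell-\eta]$ into intervals $[p,q]$ of length at most $\eps_0/(4\sigma)$. Fix one of them. Put $\nn_p=\nn+\varpi^{\eps_0}\Lambda_p$, and let $\bar x_\nu$ be a corner of $[x_\nu]_{\varpi^p}$. Since $g\in\gamma_\nu(x_\nu Y)h_\nu^{-1}\nn$, we have
\[
g\in\big(\gamma_\nu\cdot(\bar x_\nu Y)\cdot\bar h_\nu^{-1}\big)\cdot\big((x_\nu-\bar x_\nu)Y_\nu\big)\cdot\nn_p .
\]
So we have a system over $C'$ with lattice $\nn_p$ and generators $\varpi^pY_\nu$. Its other objects are $(\zeta_\nu,\bar x_\nu)$ and $(x_\nu-\bar x_\nu)/\varpi^p$, and its measures are translates of the $\mu_\nu$.

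If $0\le\tau-p\le\eps_0/(2\sigma)$, then $\varpi^{\eps_0}I_p\subset\varpi^{\eps_0/2}I_\tau\subset J_\tau$. So the lattice of this system at $(\tau-p)\one$ is exactly $M_\tau$. The system is admissible by induction. Apply Lemma \ref{stairs} to it, using $\lambda|_{[p,q]}$ in every coordinate; if this measure is zero, there is nothing to prove. The path $c(\theta)$ lies on the diagonal. Wherever $\Psi$ is differentiable, each affine function attaining the minimum has a gradient whose coordinates sum to $\Psi'\ge\beta$. With $\tilde G(\tau)=\lim_{\eps\downarrow0}\delta([g]_{M_{\tau+\eps}}/C')$, we conclude that
\[
\tilde G(q)-\tilde G(p)\ge\beta\,\lambda[p,q].
\]

Add these inequalities. Since $M_\ell\supset\Lambda(t'+\eps_0\one)$ and $B\in C'$, we obtain
\[
\beta\,\lambda[\eps_2,\ell-\eta]\le\delta([g]_{M_\ell}/C')\le G_0(t'+\eps_0\one)-G_0(\eps_2\one)\le G_0(t'+\eps_0\one)-G(0).
\]
Now use \eqref{survive} and let $\eta\to0$. Then $\eps_0,\eps_2\to0$ while $J$ stays fixed, and \eqref{adm} follows.
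\end{proof}

\section{Proof of Theorem \ref{main}, step two: boxes in $Z$}\label{finish}
We work over the base $C_0$ of Proposition \ref{window}.

\subsection{A nilpotent chart}
Let $t\in(0,\infty)^2$, and put $\kappa=\varpi^{\min(t_1,t_2)}$. Give the word $w$ the weight
\[
\omega(w)=(r\varpi^{t_1})^{(\deg w)_1}(s\varpi^{t_2})^{(\deg w)_2}\le\kappa,
\]
and put $E_w=\omega(w)X_w$. Among the bases $X_{w_0},\dots,X_{w_d}$ at $z_0$ with $w_j\in W$, choose one for which the product $\Pi(t)$ of the weights is largest. Let $e_j=E_{w_j}$.

Expand $X_w$ in the chosen basis. The coefficient of $X_{w_j}$ vanishes identically near $z_0$ unless $\omega(w)\le\omega(w_j)$. For $w\in W$ this follows from maximality and constant rank, and for other words it then follows from Lemma \ref{brackets}. So every coefficient of $E_w$ in the frame $e$ is a standard smooth function multiplied by a number in $[0,1]$. In particular, its derivatives along the frame are $O(\kappa)$.

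By the Jacobi identity, the same is true of the coefficients of $[e_j,e_k]$. The coefficient of $e_l$ in this bracket carries the factor $\omega(w_j)\omega(w_k)/\omega(w_l)$. So it is $O(\kappa)$ unless $\omega(w_l)$ is less than both $\omega(w_j)$ and $\omega(w_k)$.

Let $\dist_t$ be the metric for which the frame $e$ is orthonormal. Fix $z_*$ infinitesimally close to $z_0$. On the points at finite distance from $z_*$, all the above coefficients are constant modulo $\kappa\OO$. The bracket therefore makes $\mathfrak a=\OO^{d+1}/\kappa\OO^{d+1}$ into a Lie algebra, which is nilpotent of class at most $d+1$. Write $*$ for its Baker--Campbell--Hausdorff product and $\equiv$ for congruence modulo $\kappa\OO^{d+1}$. For $x\in\OO^{d+1}$, put $\Theta(x)=\exp(\sum x_je_j)\,z_*$. The next lemma is a variant of the analysis in \cite{NSW}.

\begin{lem}\label{chart}
\textup{(a)} The map $\Theta$ sends $\OO^{d+1}$ onto the set of points at finite distance from $z_*$, and has a finite Lipschitz constant on each bounded set.

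\textup{(b)} Let $y\in\OO^{d+1}$. If a vector field has coefficients $y+O(\kappa)$ in the frame $e$, then its time-one flow takes $\Theta(x)$ to $\Theta(x')$ for some $x'\equiv x*y$.

\textup{(c)} If $\Theta(x)=\Theta(x')$, then $x\equiv x'$.
\end{lem}
\begin{proof}
Let $A(x)$ be the matrix of $d\Theta$ in the frame $e$. Differentiating the flow equation with respect to $x$ shows that $B(\tau)=\tau A(\tau x)$ satisfies $B'=I-\ad(x)B$ and $B(0)=0$. Here $\ad$ is formed from the structure coefficients at $\Theta(\tau x)$. By Gronwall's inequality,
\[
A(x)\equiv I-\tfrac12\ad x+\tfrac16(\ad x)^2-\cdots,
\]
where the sum is finite and is computed in $\mathfrak a$. This gives the Lipschitz bound.

Order the coordinates by decreasing weight. Up to $O(\kappa)$, the matrix $A(x)^{-1}$ is unipotent and triangular, and the entries in each row are polynomials in the earlier coordinates of $x$. So for bounded $y(\tau)$, the equation $\dot x=A(x)^{-1}y(\tau)$ has bounded solutions on $[0,1]$. Hence every path of finite length from $z_*$ lifts through $\Theta$, which proves (a). For constant $y$, the curve $x*(\tau y)$ solves this equation modulo $\kappa$. Another application of Gronwall's inequality gives (b).

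For (c), flow by $-\sum x_j'e_j$. By (b), $z_*=\Theta(x'')$ for some $x''\equiv x*(-x')$. In the original coordinates, the field $E=\sum x''_je_j$ has derivative $O(\kappa)$. So its time-one flow moves $z_*$ by $E(z_*)+O(\kappa|E(z_*)|)$. This forces $x''=0$.
\end{proof}

Choose a definable maximal $1$-separated set for $\dist_t$ near $z_0$. Let $[z]_t$ be a point of it within distance $1$ of $z$, chosen definably. By Lemma \ref{chart}(a), a ball of finite radius contains finitely many points of this set. So $[z]_t$ is determined by any point at finite distance from $z$. In particular, it is determined by each of
\begin{equation}\label{determines}
[z]_{t'}\ \ (t'\ge t),\qquad(\xi_1,[u]_{r\varpi^{t_1}}),\qquad(\xi_2,[v]_{s\varpi^{t_2}}).
\end{equation}

Define
\[
G_0(t)=\delta([z]_t),\qquad G(t)=\lim_{\eps\downarrow0}G_0(t+\eps\one),\qquad\Phi(t)=\st\big(L^{-1}\log_2(\Pi(0)/\Pi(t))\big).
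\]
Then $\Phi$ is a minimum of affine functions whose gradients are total degrees of bases at $z_0$. Each of these gradients $b$ satisfies $b\cdot a\ge V(a)$.

\begin{lem}\label{transfer}
The triple $(G,\Phi,\varphi)$ is admissible on $(0,T_1)\times(0,T_2)$.
\end{lem}
\begin{proof}
It suffices to treat segments that start at $t$ and have length less than $\min(t_1,t_2)/(2d)$. Take $z_*=[z]_t$, and add it to the base.

Let $\ff$ be the free nilpotent Lie algebra of class $d+1$ on $Y_1,Y_2$. Send $Y_i$ to the coefficient vector of $E_i$ at $z_*$. This defines a homomorphism $\langle Y_1,Y_2\rangle\to\mathfrak a$. It sends each word to the coefficient vector of the corresponding $E_w$, because derivatives of coefficients are $O(\kappa)$. In particular, it is onto. Its kernel $\nn$ is a definable lattice containing $\kappa\langle Y_1,Y_2\rangle$.

For $z'=\Theta(x)$, let $g(z')\in\langle Y_1,Y_2\rangle$ be a lift of $x$. It can be chosen definably on any bounded set. By Lemma \ref{chart}(c), it is well defined modulo $\nn$. Put $g=g(z)$ and $\zeta_1=(\xi_1,[u]_{r\varpi^{t_1}})$. Let $z_1$ be the point of the fiber over $\xi_1$ whose $u$-coordinate is a corner of $[u]_{r\varpi^{t_1}}$. Write $z=\exp(x_1E_1)z_1$ with $x_1\in\OO$, and put $\gamma_1=g(z_1)$. Do the same for the index $2$.

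Lemma \ref{chart} gives \eqref{leaf}, so we have a system. The map from $u/(r\varpi^{t_1})$ to $x_1$ is bi-Lipschitz, and $\zeta_1$ determines $z_*$ by \eqref{determines}. The same holds for the index $2$. Hence the functions attached to this system are $\tau\mapsto\varphi_i(t_i+\tau)-\varphi_i(t_i)$.

Let $0\le\tau_i\le\min(t_1,t_2)/d$, and let $e'$ be the frame for $t+\tau$. Let $M\subset\OO^{d+1}$ be the span of the coefficient vectors of $e'$ at $z_*$. Then $M\supset\kappa\OO^{d+1}$, and $\Lambda(\tau)$ is the preimage of $M/\kappa\OO^{d+1}$. Thus $|\Lambda(0):\Lambda(\tau)|=\Phi(t+\tau)-\Phi(t)$.

We claim that $\dist_{t+\tau}(z,z')$ is finite if and only if $g(z)^{-1}g(z')\in\Lambda(\tau)$. Suppose that the distance is finite. By Lemma \ref{chart}(a) for $e'$, we reach $z'$ from $z$ by the flow of a constant combination of $e'$. In the frame $e$, this field has coefficients $y+O(\kappa)$ with $y\in M$, so Lemma \ref{chart}(b) applies. Conversely, if $g(z)^{-1}g(z')\in\Lambda(\tau)$, then such a flow takes $z$ to a point whose coordinates are congruent to those of $z'$. That point is joined to $z'$ by a path of length $O(\kappa)$ for $\dist_t$. This path has finite length for $\dist_{t+\tau}$, which proves the claim.

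So $[z]_{t+\tau}$ and $[g]_{\Lambda(\tau)}$ are equivalent given $z_*$. Their dimension over $z_*$ is $G_0(t+\tau)-G_0(t)$. The lemma now follows from Proposition \ref{core}.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
Fix $\theta\in(0,1)$ with $\theta a_i<\theta^*/2$ for both $i$, and let $0<\eta<\theta^*/6$. Take $C_0$ from Proposition \ref{window}. Choose $t^0,t^1,t^2$ with
\[
\varphi_i(t^0_i)=\eta,\qquad\varphi_i(t^1_i)=\eta+\theta a_i,\qquad\varphi_i(t^2_i)=2\eta+\theta a_i .
\]
Lemmas \ref{transfer} and \ref{stairs}, with $\lambda_i$ the restriction of $\mu_i$ to $[t_i^0,t_i^1]$, give
\[
\delta([z]_{t^2}/C_0)\ge G(t^1)-G(t^0)\ge\theta V(a).
\]
Let $C'=C_0\cup\{[z]_{t^2}\}$. Then $\delta(z/C')\le H-\theta V(a)$. By \eqref{determines},
\[
\delta(z/\xi_i,C')\ge h_i-\eta-\varphi_i(t_i^2)=h_i-\theta a_i-3\eta .
\]
Since $\eta$ is arbitrary, this proves Proposition \ref{step}, and with it Theorem \ref{main}.\qed

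\section{The corollaries and the lower bounds}
\begin{proof}[Proof of Corollaries \ref{cor3} and \ref{corQ}]
When $d=3$, one of $X_{112}$ and $X_{212}$ completes $X_1,X_2,X_{12}$ to a basis. The total degree is $(4,3)$ or $(3,4)$, and every other basis has total degree at least $(4,4)$.

In general, the number of words of length $j$ in a basis is at most the dimension of the degree $j$ part of the free Lie algebra on two generators. These dimensions are $2,1,2,3,6,\dots$, and they are at most $2^j$. This gives the lower bounds for $Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cortrans}]
Use coordinates $(x,t)$ on $Z$, with $\pi_2=x$ and $\pi_1=x-\gamma(t)$. Then $X_1=\partial_t+\gamma'(t)\cdot\partial_x$ and $X_2=\partial_t$. For a word of length $j\ge2$, the field $X_w$ is $0$ or $\pm\gamma^{(j)}(t)\cdot\partial_x$. So every point with $t\in I$ is regular, and each $b\in\BB$ lies on the segment from $(d,q)$ to $(q,d)$. The terms of \eqref{mainbound} are thus bounded by the larger of the two endpoint terms.

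Divide $\FF^d$ into unit cubes, and apply Theorem \ref{main} in each. By translation invariance the constant is the same in every cube. Each translate of $\gamma(I)$ meets $O(1)$ cubes, and $(d+q)/D\ge1$. Summing with H\"older's inequality gives the first assertion.

For the second, apply this bound to the points $B+S$ and the translates of the arc by elements of $B$, where $B$ is the $j$-fold sumset of $S$. There are at least $|B||S|$ incidences. Up to factors $|S|^{O(j\eps)}$, we get
\[
|B+S|\gtrsim\min\big(|B||S|,\ |S|^{D/q}|B|^{1-1/q}\big).
\]
The iterates of $\beta\mapsto\min(\beta+1,\,D/q+(1-1/q)\beta)$, starting from $1$, converge to $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
The fields are left invariant, so every point is regular. Choose a basis of the Lie algebra consisting of words. Divide each word of length $j$ by $R^{j-1}$, where $R$ is a sufficiently divisible integer. The integer span of the new basis is then a group.

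Let $A_1,A_2\ge1$, with $A_1=A_2$ if the algebra is graded only by length. Let $\Omega$ be the set of elements of this group whose coordinate along each basis word $w$ is at most $A_1^{(\deg w)_1}A_2^{(\deg w)_2}$ in absolute value. Then $|\Omega|\approx A_1^{b_1}A_2^{b_2}$, where $b$ is the total degree of the basis. Multiplying $\Omega$ on the right by the elements $jX_i$ with $|j|\le A_i$ stays inside a constant multiple of this box. So $|\pi_i\Omega|\lesssim|\Omega|/A_i$. A dilation of the group moves $\Omega$ into $K$.

Finally, let $T=(m^{b_2}n^{b_1})^{1/(b_1+b_2-1)}$, and take $A_1$ and $A_2$ to be small constant multiples of $T/n$ and $T/m$. (If either ratio is bounded, a single fiber or a set of disjoint incidences already gives $\gtrsim T$.) This gives $\gtrsim T$ incidences with at most $m$ points and $n$ curves.
\end{proof}

\section{Open problems and future work}
\subsection{Removing the compactness hypothesis}
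For an algebraic family, we expect \eqref{mainbound} to hold for all finite sets that avoid a fixed proper subvariety of $Z$. Our proof does not give this, because \eqref{turn} and Lemma \ref{chart} lose their uniformity near infinity and near points that are not regular.

\subsection{The $\eps$ loss}
We do not know whether the factor $(mn)^\eps$ can be removed when $d\ge3$. It enters because the proof needs both $h_1$ and $h_2$ to be positive.

\subsection{Fibers of higher dimension}
It would be interesting to treat families of surfaces, and families of curves with more than $d$ parameters. The information in a fiber can then concentrate near a submanifold, so a single scale per fiber no longer suffices.

\begin{thebibliography}{99}
\bibitem{BCSTT} A.~Basit, A.~Chernikov, S.~Starchenko, T.~Tao, C.-M.~Tran. Zarankiewicz's problem for semilinear hypergraphs. \emph{Forum Math. Sigma} 9:e59. 2021.
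\bibitem{BB} M.~Bays, E.~Breuillard. Projective geometries arising from Elekes--Szab\'o problems. arXiv:1806.03422.
\bibitem{Christ} M.~Christ. Convolution, curvature, and combinatorics: a case study. \emph{Internat. Math. Res. Notices} 19:1033--1048. 1998.
\bibitem{DHV} S.~Dendrinos, K.~Hughes, M.~Vitturi. Some subcritical estimates for the $\ell^p$-improving problem for discrete curves. arXiv:2012.06247.
\bibitem{FOP} K.~F\"assler, T.~Orponen, A.~Pinamonti. Planar incidences and geometric inequalities in the Heisenberg group. arXiv:2003.05862.
\bibitem{GK} L.~Guth, N.~Katz. On the Erd\H os distinct distances problem in the plane. \emph{Ann. of Math.} 181:155--190. 2015.
\bibitem{Hochman} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180:773--822. 2014.
\bibitem{Hr} E.~Hrushovski. On pseudo-finite dimensions. \emph{Notre Dame J. Form. Log.} 54:463--495. 2013.
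\bibitem{HST} K.~Huang, B.~Stovall, S.~Tammen. Incidences among flows. arXiv:2509.08937.
\bibitem{Lewko} M.~Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023.
\bibitem{MX} C.~Miao, R.~Xie. The Szemer\'edi--Trotter estimate in finite field with its applications. arXiv:2609.35190.
\bibitem{NSW} A.~Nagel, E.~Stein, S.~Wainger. Balls and metrics defined by vector fields I: basic properties. \emph{Acta Math.} 155:103--147. 1985.
\bibitem{OAI} OpenAI. A power saving for planar unit distances. Preprint, github.com/openai/math. 2026.
\bibitem{SSS} M.~Sharir, A.~Sheffer, N.~Solomon. Incidences with curves in $\RR^d$. arXiv:1512.08267.
\bibitem{SS} M.~Sharir, N.~Solomon. On rich points and incidences with restricted sets of lines in 3-space. arXiv:2012.11913.
\bibitem{SSZ} M.~Sharir, N.~Solomon, O.~Zlydenko. Incidences between points and curves with almost two degrees of freedom. arXiv:2003.02190.
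\bibitem{SlT} D.~Sleator, R.~Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.} 26:362--391. 1983.
\bibitem{SolTao} J.~Solymosi, T.~Tao. An incidence theorem in higher dimensions. \emph{Discrete Comput. Geom.} 48:255--280. 2012.
\bibitem{ST} E.~Szemer\'edi, W.~Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3:381--392. 1983.
\bibitem{TW} T.~Tao, J.~Wright. $L^p$ improving bounds for averages along curves. \emph{J. Amer. Math. Soc.} 16:605--638. 2003.
\bibitem{Toth} C.~T\'oth. The Szemer\'edi--Trotter theorem in the complex plane. \emph{Combinatorica} 35:95--126. 2015.
\bibitem{Zahl} J.~Zahl. A Szemer\'edi--Trotter type theorem in $\RR^4$. \emph{Discrete Comput. Geom.} 54:513--572. 2015.
\end{thebibliography}
\end{document}
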